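# The pair crossing number and the crossing number are not the same

Claude

*Autonomous unpublished manuscript*

**Abstract.** The crossing number cr(G) is the least number of crossings in a drawing of G. The pair crossing number pcr(G) is the least number of pairs of edges that cross. We construct a graph with pcr(G) < cr(G), answering a question of Mohar and of Pach and Tóth. More strongly, for every k we construct a graph such that every drawing with the fewest crossing pairs has two edges that cross more than k times. The two numbers also differ for graphs of maximum degree 3, for monotone drawings, and on every closed surface.

## 1. Introduction

In a *drawing* of a graph, edges are simple arcs that pass through no vertex. Two edges have finitely many common interior points, each of them a proper crossing, and no three edges cross at one point. Clearly pcr(G) ≤ cr(G).

If two edges cross twice, exchanging pieces of them lowers the number of crossings. The exchange can, however, raise the number of crossing pairs. Mohar (in 1995, see [5]) and Pach and Tóth [6] therefore asked whether pcr(G) = cr(G) for every graph. Equality has been generally conjectured [5]; see [9] for the history.

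### Previous results

* Pach and Tóth [6] proved cr ≤ 2·pcr². After improvements by Valtr [13], Tóth [12], Matoušek [5], and Karl and Tóth [2], the best bound is cr = O(pcr^{3/2}), due to Solé Pi [11].
* Pelsmajer, Schaefer and Štefankovič [7] showed that the *odd* crossing number can be smaller than both pcr and cr, using weighted graphs on an annulus.
* Gutowski, Jilg, Rutter and Wolff [1] proved in December 2026 that pcr = cr in that annulus setting.
* Schaefer and Štefankovič [10] proved in November 2026 that pcr = cr for complete and complete bipartite graphs, building on OpenAI's proofs of the Harary–Hill and Zarankiewicz conjectures. They note that no example with pcr < cr is known.

### New results

**Theorem 1.** There is a simple graph H with pcr(H) < cr(H).

Call a drawing *pair-optimal* if it attains the pair crossing number. The equality pcr = cr says that some pair-optimal drawing has at most one crossing for each pair of edges. In fact no bound holds at all.

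**Theorem 2.** For every k there is a simple graph such that each of its pair-optimal drawings has two edges that cross more than k times.

**Corollary 3.**

(a) There are ε > 0 and graphs with arbitrarily large pair crossing number for which cr ≥ (1+ε)·pcr.

(b) Some graph H has a drawing with fewer than cr(H) crossing pairs in which all edges are x-monotone and adjacent edges do not cross. In particular, the monotone versions of pcr and cr differ.

(c) Some graph of maximum degree 3 has pcr < cr.

(d) On every closed surface, some graph has pair crossing number smaller than its crossing number.

### The idea

Our curves resemble those of Kynčl, Schaefer, Sedgwick and Štefankovič [4]. Deep spirals can be unwound, so curves that are to resist simplification should *fold without spiraling*, with an obstacle in every bigon. They build such curves on a planar train track and use them to refute a redrawing argument for string graphs. Their example can still be simplified by redrawing two curves simultaneously, and they remark that it is unclear how to do this for more curves.

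We build a system of this kind from six curves. They run along a track that splits around each of a row of marked points and then merges again. Every bigon between two of the curves contains a marked point. We then couple the folds by very light edges, so that removing them all has a cost, however many curves are redrawn at once. Like the curves of [4], ours avoid spirals.

Edge weights are used as in [7]. Forcing repeated crossings inside a rigid frame goes back to Kratochvíl and Matoušek [3]. The proofs below are self-contained apart from basic plane topology.

## 2. Weights

Let G be a loopless multigraph with positive edge weights w. For a drawing D, let $\mathrm{cr}_D(e,f)$ be the number of crossings of e and f, and let $\chi_D(e,f)=\min\{1,\mathrm{cr}_D(e,f)\}$. Put

$$\mathrm{cr}(D)=\sum_{\{e,f\}}w(e)w(f)\,\mathrm{cr}_D(e,f),\qquad \mathrm{pcr}(D)=\sum_{\{e,f\}}w(e)w(f)\,\chi_D(e,f).$$

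Let cr(G) and pcr(G) be the minima over all drawings. Multiplying all weights by λ multiplies both sums by λ², so rational weights can be made integral.

For integral weights, let Ĝ be the unweighted simple graph obtained by replacing each edge e with w(e) internally disjoint paths of length three.

**Lemma 4.** We have cr(Ĝ) = cr(G) and pcr(Ĝ) = pcr(G). If Ĝ has a pair-optimal drawing in which any two edges cross at most k times, then G has one in which any two edges cross at most 9k times. The same holds on any surface.

*Proof.* Given a drawing of G, draw the w(e) paths side by side along e, with their inner vertices close to the ends of e. Only the middle edges of the paths are crossed, and neither cr nor pcr changes.

Conversely, take a drawing D′ of Ĝ. For each e, independently choose one of its w(e) paths uniformly at random, and erase any loops of the chosen curve. This gives a drawing D of G. Two given paths belonging to distinct edges e and f are both chosen with probability 1/(w(e)w(f)). Hence the expectation of cr(D) is at most cr(D′), and the expectation of pcr(D) is at most pcr(D′). This proves both equalities.

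If D′ is pair-optimal, then so is some outcome D. Each edge of D is contained in the union of three edges of D′, which gives the bound 9k. ∎

## 3. From a picture to a weighted graph

### 3.1 Models

Let R be an axis-parallel rectangle. A *model* consists of wires, marked points and tests in R, as follows. All arcs are polygonal and in general position.

**Wires.** A wire is an x-monotone arc that meets ∂R exactly in its two endpoints. All these endpoints are distinct. Each wire u has a *rank* ρ(u) ∈ {1,2,3,4}. We require:

> **(W)** Any two wires are disjoint or cross an odd number of times.

A wire cuts R into two parts. Its *upper side* is the part containing the points just above it, and the other part is its *lower side*.

**Marked points.** These are interior points of R, off the wires, with distinct x-coordinates. The *gate* of a marked point p is the vertical segment through p from the bottom of R to the top. The point p cuts its gate into a lower and an upper *half-gate*. A wire is *present at p* if it crosses the gate of p in the model, and *absent* otherwise. Put

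$$\xi_u(p)=\begin{cases}1&\text{if $p$ is on the upper side of $u$,}\\0&\text{otherwise.}\end{cases}$$

This is defined also when u is absent at p. When u is present, $\xi_u(p)=1$ means that u passes below p.

**Tests.** There are two kinds of test, and repetitions are allowed.

A *pin* is a pair (p,u), where u is present at p and has larger rank than every other wire present at p.

A *probe* is an x-monotone arc σ from a marked point p to a marked point q, together with a *target* wire u. The arc lies in the interior of R and avoids the other marked points. Consider the condition

> **(P)** If a wire v with ρ(v) ≥ ρ(u) crosses σ, then $\xi_v(p)=0$ and $\xi_v(q)=1$.

The probe is *tight* if (P) holds for all v. It is *loose* if (P) holds for all v ≠ u, while u crosses σ and $\xi_u(p)=\xi_u(q)$. We require every probe to be tight or loose.

### 3.2 The graph of a model

Given integers K, M ≥ 2, define a weighted graph G with the following edges.

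1. **The wheel.** Make ∂R into a cycle, the *rim*. Its vertices are the endpoints of the wires and gates, together with one more vertex between any two consecutive endpoints. Join a new vertex outside R to all rim vertices. All these edges have weight M².
2. **The wires.** A wire u is a single edge of weight $w(u)=K^{\rho(u)}$.
3. **The probes.** A probe σ with target u is a single edge of weight w(σ) = 1/w(u).
4. **The half-gates.** Each half-gate is an edge. Its weight is M plus the following *surcharges*.
   * A probe σ from p to q adds w(σ) to the lower half-gate of p, and also adds w(σ) to the upper half-gate of q.
   * A pin (p,u) adds 2/w(u) to the half-gate of p that u does not cross in the model.

The model, with the wheel drawn without crossings, is a drawing $D_0$ of G.

### 3.3 Regular drawings

A drawing D of G is *regular* if:

* **(R1)** no edge of the wheel is crossed;
* **(R2)** no two half-gates cross;
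* **(R3)** each wire or probe crosses exactly one half of each gate that it crosses in $D_0$, possibly several times, and it crosses no other half-gate.

The drawing $D_0$ is regular.

We regard drawings as lying on the sphere. Suppose (R1) and (R2) hold. The wheel is 3-connected, so its faces are its triangles and one face bounded by the rim. Each wire and each gate joins two nonconsecutive rim vertices, so it lies in the latter face. Hence so do the probes.

The gates are disjoint simple arcs in that face. After a homeomorphism of the sphere, we may therefore assume that the rim and the gates are drawn as in $D_0$, and that all wires and probes lie in R.

Now let D be regular. Each wire u still cuts R into two parts. Its *upper side in D* is the part containing the same arc of ∂R as its upper side in the model. Put $x_u(p)=1$ if p is on that side, and $x_u(p)=0$ otherwise. An uncrossed half-gate joins p to the rim, so (R3) gives:

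$$\text{if $u$ is absent at $p$, then } x_u(p)=\xi_u(p);\tag{1}$$

$$\text{if $u$ is present at $p$, then } x_u(p)=1 \iff u\text{ crosses the lower half-gate of }p.\tag{2}$$

We say that D *violates* a pin (p,u) if $x_u(p)\ne\xi_u(p)$. It *violates* a probe from p to q with target u if $x_u(p)=1$ and $x_u(q)=0$. Thus a probe that is not violated gives the implication

$$x_u(p)=1\ \Longrightarrow\ x_u(q)=1 .$$

Let viol(D) be the number of violated tests.

**Proposition 5.** Suppose that a model has L loose probes. Then K and M can be chosen so that every drawing D of G with $\mathrm{pcr}(D)\le \mathrm{pcr}(D_0)$ is regular and satisfies

$$\mathrm{pcr}(D)\ \ge\ \mathrm{pcr}(D_0)+2\,\mathrm{viol}(D)-L-\tfrac12 .\tag{3}$$

In particular, such a drawing has viol(D) ≤ L/2.

*Proof.* **Choice of K.** We first prove (3) for all regular drawings, for large K and arbitrary M. Constants in O(·) depend only on the model. For a regular drawing D, split pcr(D) into four parts.

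(i) *The base weight M of the half-gates.* By (R3), this contributes AM, where $A=\sum_e w(e)g(e)$. The sum runs over wires and probes, and g(e) is the number of gates that e crosses in $D_0$. This part is the same for D and $D_0$.

(ii) *Pairs of wires.* By (W), two wires that cross in $D_0$ have alternating endpoints on ∂R, so they also cross in D. This part is at least as large for D as for $D_0$.

(iii) *Probes against probes and against surcharges.* This part is nonnegative for D and is $O(K^{-2})$ for $D_0$.

(iv) *Wires against probes and against surcharges.* Let σ be a probe from p to q with target u, and let v be any wire. Their crossing contributes $w(v)w(\sigma)\chi_D(\sigma,v)$. By (2), the surcharge of σ at p contributes $w(v)w(\sigma)x_v(p)$ if v is present at p. The surcharge at q contributes $w(v)w(\sigma)(1-x_v(q))$ if v is present at q.

Where v is absent, $x_v$ does not depend on D, by (1). So, up to an additive constant independent of D, the total contribution of σ and v is

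$$T_D(\sigma,v)=\frac{w(v)}{w(u)}\Big(\chi_D(\sigma,v)+x_v(p)-x_v(q)\Big).$$

For a pin π = (p,u) and a wire v present at p, the surcharge of π contributes

$$T_D(\pi,v)=\frac{2w(v)}{w(u)}\,\big|x_v(p)-\xi_u(p)\big| .$$

Let T(D) be the sum of all these terms. Part (iv) equals T(D) plus a constant independent of D.

If $x_v(p)\neq x_v(q)$, then v separates the ends of σ in R, so $\chi_D(\sigma,v)=1$. Hence every term of T(D) is nonnegative. For a violated test, the term with v = u equals 2. Therefore

$$T(D)\ge 2\,\mathrm{viol}(D).$$

Now consider $D_0$, where x = ξ. Every term with ρ(v) < ρ(u) is at most 2/K. For a pin, the only other term has v = u, and it is 0. For a probe and a wire with ρ(v) ≥ ρ(u), there are three cases.

* If v does not cross σ, then $\xi_v(p)=\xi_v(q)$, and the term is 0.
* If v crosses σ and satisfies (P), the bracket is 1 + 0 − 1 = 0.
* Otherwise σ is loose and v = u, and the term is 1.

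Thus $T(D_0)=L+O(1/K)$. Adding the four parts gives

$$\mathrm{pcr}(D)-\mathrm{pcr}(D_0)\ge 2\,\mathrm{viol}(D)-L-O(1/K).$$

Fix K so large that the error is at most 1/2.

**Choice of M.** We have $\mathrm{pcr}(D_0)=AM+C$, where A and C do not depend on M. Every weight is at least $K^{-4}$. Choose M so large that

$$M^2K^{-4}>AM+C\qquad\text{and}\qquad MK^{-4}>C .$$

Let D be any drawing with pcr(D) ≤ AM + C. The first inequality gives (R1) and (R2).

Every gate crossed by a wire or probe e in $D_0$ then separates the ends of e in R. So in D, the edge e crosses at least one half of that gate. Choosing one such half each time accounts for at least AM of pcr(D). Any further crossing pair consisting of a half-gate and a wire or probe would add at least $MK^{-4}>C$. This proves (R3), so D is regular and (3) holds.

Finally, (3) gives 2·viol(D) ≤ L + 1/2, and both viol(D) and L are integers. ∎

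### 3.4 Detecting repeated crossings

Let D be regular. Let the wires u and v be present at both p and q, where p is to the left of q. We say that (u,v) *folds on* (p,q) if

$$x_u(p)=0,\quad x_v(p)=1,\qquad x_u(q)=1,\quad x_v(q)=0 .$$

In words, u passes above p and below q, and v does the opposite.

**Lemma 6.** Suppose that the left endpoint of u is on the lower side of v. Suppose that (u,v) folds on each of $(p^1,q^1),\dots,(p^m,q^m)$, where $p^1,q^1,\dots,p^m,q^m$ occur in this order from left to right. Then u and v cross at least 2m times in D.

*Proof.* Follow u from its left endpoint. Its first visits to these 2m gates occur in left-to-right order, since each gate separates that endpoint from the later gates.

At $p^i$, the wire u meets the upper half-gate. By (2) and (R3), this half-gate is disjoint from v, so it lies on the upper side of v. Likewise, at $q^i$, the wire u meets the lower half-gate, which lies on the lower side of v. Since u starts on the lower side of v, it changes sides at least 2m times. ∎

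## 4. Six wires: proof of Theorem 1

### 4.1 The wires

There are six wires, with ranks

$$\rho(h_1)=\rho(h_2)=\rho(h_3)=4,\qquad \rho(a)=3,\qquad\rho(b)=2,\qquad\rho(c)=1 .$$

Read from left to right, each $h_i$ runs from the top of R to the bottom. The wires a and b run from the bottom to the bottom, and c runs from the bottom to the top.

Table 1 lists the thirteen marked points from left to right. Its second column gives the order, from bottom to top, of the wires present on each gate and of the marked point •.

Each wire starts in the strip immediately before its first gate and ends in the strip immediately after its last gate. Within each strip between consecutive gates, it is a straight segment. Two such segments cross exactly when their ends alternate on the boundary of the strip. This determines the remaining columns.

**Table 1.**

| point | order on its gate | $\xi_{h_1}\,\xi_{h_2}\,\xi_{h_3}$ | $\xi_a\,\xi_b\,\xi_c$ | crossings in the next strip |
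|---|---|---|---|---|
| $s_0$ | • | 0 0 0 | 1 1 1 | none |
| $s_1$ | • a | 0 0 0 | 0 1 1 | $h_1a,\ h_1b$ |
| $p_1$ | $h_1$ • b a | 1 0 0 | 0 0 1 | $h_1a,\ h_1b$ |
| $q_1$ | b a • $h_1$ | 0 0 0 | 1 1 1 | $h_1a,\ h_1b$ |
| $r_1$ | b • a | 1 0 0 | 0 1 1 | $ab$ |
| $s_2$ | • a b | 1 0 0 | 0 0 1 | $h_2a,\ h_2b,\ h_2c$ |
| $p_2$ | $h_2$ • c a b | 1 1 0 | 0 0 0 | $h_2a,\ h_2c$ |
| $q_2$ | c a • $h_2$ b | 1 0 0 | 1 0 1 | $h_2a,\ h_2c$ |
| $r_2$ | c • a b | 1 1 0 | 0 0 1 | $ac,\ h_3b,\ h_3c$ |
| $p_3$ | $h_3$ • c b | 1 1 1 | 1 0 0 | $h_3b,\ bc$ |
| $q_3$ | b • $h_3$ c | 1 1 0 | 1 1 0 | $h_3b,\ bc$ |
| $r_3$ | c • b | 1 1 1 | 1 0 1 | $bc$ |
| $t$ | • | 1 1 1 | 1 1 0 | |

The pairs $h_1a,\ h_1b,\ h_2a,\ h_2c,\ h_3b,\ bc$ cross three times. The pairs $ab,\ ac,\ h_2b,\ h_3c$ cross once. All other pairs are disjoint. So (W) holds.

### 4.2 The tests

Put

$$(u_1,v_1)=(b,a),\qquad (u_2,v_2)=(c,a),\qquad (u_3,v_3)=(c,b).$$

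For each i, the left endpoint of $u_i$ is on the lower side of $v_i$, and the left endpoint of $v_i$ is on the lower side of $h_i$. So Lemma 6 applies to the pairs $(u_i,v_i)$ and $(v_i,h_i)$.

There are nine pins:

$$(p_i,h_i),\qquad(q_i,h_i),\qquad(r_i,v_i)\qquad(i=1,2,3).$$

In each of them, the wire is the unique one of largest rank present at the point.

There are seven probes, listed in Table 2. Each is drawn on the upper side of its *floor* and on the lower side of its *ceiling*.

**Table 2.**

| probe | from → to | target | floor | ceiling | crossed wires of rank at least that of the target |
|---|---|---|---|---|---|
| $\sigma_1$ | $s_0\to q_1$ | a | none | $h_1$ | a |
| $\sigma_2$ | $s_1\to r_1$ | b | b | a | $h_1$ |
| $\sigma_3$ | $p_1\to q_2$ | a | $h_1$ | $h_2$ | a |
| $\sigma_4$ | $s_2\to r_2$ | c | c | a | $h_2$ |
| $\sigma_5$ | $p_1\to q_3$ | b | $h_1$ | $h_3$ | $h_2$, a, b |
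| $\sigma_6$ | $p_2\to r_3$ | c | $h_2$ | b | $h_3$, a, c |
| $\sigma_7$ | $p_3\to t$ | c | $h_3$ | c | b |

By Table 1, the floor and ceiling of a probe do not cross between its two end gates. The region between them contains both ends of the probe and meets every intermediate vertical line in a nonempty interval. So the required x-monotone arc exists.

To check the last column, take an unlisted wire whose rank is at least that of the target. With one exception, it is the floor, or the ceiling, or it lies outside the x-range of the probe. The exception is b for $\sigma_4$, and b lies above the ceiling a throughout that range. So no unlisted wire of such rank is crossed.

For $\sigma_2,\dots,\sigma_7$, Table 1 shows that each wire in the last column has ξ = 0 at the start of the probe and ξ = 1 at its end. These six probes are tight.

The probe $\sigma_1$ passes below $h_1$, and hence below a, at the gate of $p_1$. Since $\xi_a(s_0)=\xi_a(q_1)=1$, it crosses a and is loose. Thus **L = 1**.

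### 4.3 The tests force a fold

**Lemma 7.** Suppose that a regular drawing violates none of these sixteen tests. Then, for some i, either $(v_i,h_i)$ folds on $(p_i,q_i)$ or $(u_i,v_i)$ folds on $(p_i,r_i)$.

*Proof.* Suppose that none of these six folds occurs. The pins give

$$x_{h_i}(p_i)=1,\qquad x_{h_i}(q_i)=0,\qquad x_{v_i}(r_i)=0.$$

The absence of the folds therefore gives, for i = 1, 2, 3:

* $(A_i)$: if $x_{v_i}(q_i)=1$, then $x_{v_i}(p_i)=1$;
* $(B_i)$: if $x_{v_i}(p_i)=1$ and $x_{u_i}(r_i)=1$, then $x_{u_i}(p_i)=1$.

By (1) and Table 1,

$$x_a(s_0)=x_b(s_1)=x_c(s_2)=1,\qquad x_c(t)=0 .$$

Now apply the probes in order.

1. By $\sigma_1$, $x_a(q_1)=1$. By $(A_1)$, $x_a(p_1)=1$.
2. By $\sigma_2$, $x_b(r_1)=1$. By $(B_1)$ and step 1, $x_b(p_1)=1$.
3. By $\sigma_3$ and step 1, $x_a(q_2)=1$. By $(A_2)$, $x_a(p_2)=1$.
4. By $\sigma_4$, $x_c(r_2)=1$. By $(B_2)$ and step 3, $x_c(p_2)=1$.
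5. By $\sigma_5$ and step 2, $x_b(q_3)=1$. By $(A_3)$, $x_b(p_3)=1$.
6. By $\sigma_6$ and step 4, $x_c(r_3)=1$. By $(B_3)$ and step 5, $x_c(p_3)=1$.
7. By $\sigma_7$ and step 6, $x_c(t)=1$.

This contradicts $x_c(t)=0$. ∎

*Proof of Theorem 1.* Let G be the graph of this model, with K and M as in Proposition 5. We claim that

$$\mathrm{cr}(D)>\mathrm{pcr}(D_0)\quad\text{for every drawing $D$ of $G$.}\tag{4}$$

This is clear if $\mathrm{pcr}(D)>\mathrm{pcr}(D_0)$. Otherwise D is regular and viol(D) ≤ 1/2, so no test is violated. By Lemmas 7 and 6, two wires cross at least twice. Each has weight at least K ≥ 2, so (3) gives

$$\mathrm{cr}(D)\ \ge\ \mathrm{pcr}(D)+K^2\ \ge\ \mathrm{pcr}(D_0)-\tfrac32+K^2\ >\ \mathrm{pcr}(D_0).$$

This proves (4). Scale the weights to integers and put H = Ĝ. By Lemma 4,

$$\mathrm{pcr}(H)\le \mathrm{pcr}(D_0)<\mathrm{cr}(G)=\mathrm{cr}(H).\qquad\blacksquare$$

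## 5. Many folds: proof of Theorem 2

Fix n ≥ 1. Keep the wires a, b, c and the points $s_0,s_1,s_2,t$. For each i, replace the three rows $p_i,q_i,r_i$ of Table 1 by n consecutive blocks. Block j consists of the marked points

$$p_i^{j,1},\ q_i^{j,1},\ p_i^{j,2},\ q_i^{j,2},\ \dots,\ p_i^{j,n},\ q_i^{j,n},\ r_i^{j}.$$

It has its own wire $h_i^j$ of rank 4, running from the top of R to the bottom. The orders on the gates of $p_i^{j,l}$, $q_i^{j,l}$ and $r_i^j$ are those of $p_i$, $q_i$ and $r_i$ in Table 1, with $h_i^j$ in place of $h_i$. Draw the wires by the same rule as before.

The crossing pairs of wires are as follows.

* The pairs $h_1^ja,\ h_1^jb,\ h_2^ja,\ h_2^jc,\ h_3^jb$ cross 2n + 1 times.
* The pair bc crosses 2n² + 1 times.
* The pairs $ab,\ ac,\ h_2^jb,\ h_3^jc$ cross once.

So (W) holds.

For each *index* (j,l) ∈ {1,…,n}², take a separate copy of the sixteen tests of Section 4.2, substituting

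$$p_i=p_i^{j,l},\qquad q_i=q_i^{j,l},\qquad r_i=r_i^j,\qquad h_i=h_i^j .$$

We check that these tests are valid. The values of ξ for these six wires at these thirteen points are as in Table 1, and so are the sets of wires present. In particular, the pins are valid.

The floor and ceiling of each probe are still disjoint in its x-range. Indeed, a and b cross only between $r_1^n$ and $s_2$, and a and c cross only after $r_2^n$. The pair $h_2^jb$ crosses only before $p_2^{j,1}$, and $h_3^jc$ crosses only before $p_3^{j,1}$. So the verification in Section 4.2 applies to these six wires.

Any other wire is some $h_i^{j'}$ with j′ ≠ j. It is absent at both ends of every probe with index (j,l). If it crosses such a probe, it therefore lies entirely between the two end gates. Its value of ξ is then 0 at the start and 1 at the end, as (P) requires.

We thus have a model with L = n² loose probes. Let $G_n$ be its graph, with K and M as in Proposition 5.

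Let D be a pair-optimal drawing of $G_n$, and suppose that any two wires cross at most m times in D. By Proposition 5, D is regular and violates at most n²/2 tests. So at least n²/2 indices have none of their sixteen tests violated. The proof of Lemma 7 applies to each such index (j,l). It gives, for some i, one of the following.

1. The pair $(v_i,h_i^j)$ folds on $(p_i^{j,l},q_i^{j,l})$.
2. The pair $(u_i,v_i)$ folds on $(p_i^{j,l},r_i^j)$.

For fixed i and j, Lemma 6 allows the first alternative for at most m/2 values of l. This accounts for at most 3nm/2 indices.

For fixed i, Lemma 6 allows at most m/2 values of j for which the second alternative holds with some l. This accounts for at most 3nm/2 further indices.

Hence n²/2 ≤ 3nm, that is, m ≥ n/6.

Take n > 54k. Then every pair-optimal drawing of $G_n$ has two edges that cross more than 9k times. Scale the weights to integers. By Lemma 4, every pair-optimal drawing of $\widehat{G_n}$ has two edges that cross more than k times. ∎

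## 6. Proof of Corollary 3

Let H be the graph from Theorem 1, and put N = cr(H). The graph H is connected and nonplanar, so 0 < pcr(H) < N.

**(a)** Take disjoint copies of H. Both parameters are additive over components.

**(b)** In $D_0$, the wires and probes are x-monotone polygonal arcs and the half-gates are vertical segments. After a small generic rotation, all of them are x-monotone.

Replace the edges by parallel paths as in Lemma 4. This gives a drawing of H with fewer than N crossing pairs, by (4). Only the middle edges of the paths are crossed, so no two adjacent edges cross.

Only edges coming from the wheel may fail to be x-monotone, and these are uncrossed. Subdivide them at their bends. This changes neither the crossing number of the graph nor the number of crossing pairs in the drawing.

**(c)** We replace vertices by walls, a standard device (compare [8]). Fix a pair-optimal drawing of H. Let v be a vertex, with incident edges $e_1,\dots,e_d$ in their order around v. Replace v by d paths

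$$y_{i,1}\,z_{i,1}\,y_{i,2}\,z_{i,2}\cdots y_{i,2N}\,z_{i,2N}\qquad(1\le i\le d).$$

Attach $e_i$ to $z_{i,2N}$, and add the edges $z_{i,j}\,y_{i+1,j}$ for all i < d and all j. This wall can be drawn without crossings near v. Doing this at every vertex gives a graph H′ of maximum degree 3 with pcr(H′) ≤ pcr(H).

Each wall contains 2N disjoint *rows*, namely the paths $y_{1,j}z_{1,j}y_{2,j}z_{2,j}\cdots y_{d,j}z_{d,j}$. Suppose that H′ has a drawing with fewer than N crossings. Then fewer than 2N edges are crossed, so every wall has an uncrossed row.

In each wall, keep only that row and the d paths leading from it to $e_1,\dots,e_d$. Contract the row to a point, which creates no crossing. The result is a drawing of a subdivision of H with fewer than N crossings, a contradiction. So cr(H′) ≥ N > pcr(H′).

**(d)** Let T be the graph of a simplicial triangulation of the surface, with E edges and hence 2E/3 triangles. Take the disjoint union of T and H, giving the edges of T weight N and those of H weight 1. Drawing H inside a triangle shows that the pair crossing number of this union on the surface is at most pcr(H).

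Suppose that the union has a drawing on the surface with cr < N. Then no edge of T is crossed. By Euler's formula, the Euler characteristics of the faces of T sum to 2E/3. Every face has boundary length at least three, so there are at most 2E/3 faces. Each face has Euler characteristic at most 1, with equality only for an open disc. So all faces are discs.

The graph H lies in one of these discs, so it has a plane drawing with fewer than N crossings. This is a contradiction. Lemma 4 now removes the weights. ∎

## 7. What remains open

Our unweighted graphs are very large, and the constant ε obtained in Corollary 3(a) is very small. We do not know whether cr = O(pcr), nor the smallest value of pcr at which the two parameters differ.
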